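\documentclass[12pt,a4paper,reqno,oneside]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\allowdisplaybreaks

\begin{document}

\title[Sharp thresholds for fractional SDE's with local time drift]{Sharp Thresholds for Strong Solutions of SDE's with Local Time Drift and Multidimensional Fractional Brownian Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

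\begin{abstract}
We determine when the $d$-dimensional equation $X_t=x+\alpha L_t(X)\boldsymbol 1_d+B^H_t$ can be solved, where $B^H$ is a fractional Brownian motion, $L(X)$ is the local time of $X$ at the origin and $\alpha\neq0$. If $H<1/(d+1)$, there is a strong solution and it is pathwise unique. This solution is Malliavin differentiable if and only if $H<1/(d+2)$. If $1/(d+1)\le H<1/d$, there is no solution, not even a weak one, except in the case of skew Brownian motion. In particular, for $d\ge2$ the equation has no solution at the critical index $H=1/(d+1)$, however small $\alpha$ is. The proofs use a comparison theorem, scaling, time reversal and reflection positivity.
\end{abstract}

\maketitle

\section{Introduction}

Let $B^H$ be a $d$-dimensional fractional Brownian motion with Hurst parameter $H\in(0,1)$. Its components are independent centered Gaussian processes with covariance $\frac12(|t|^{2H}+|s|^{2H}-|t-s|^{2H})$. This paper is about the stochastic differential equation (SDE)
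\begin{equation}\label{SDE}
X_t=x+\alpha L_t(X)\boldsymbol 1_d+B^H_t,\qquad 0\le t\le T,
\end{equation}
with $x\in\R^d$, $\alpha\in\R$ and $\boldsymbol 1_d=(1,\dots,1)$. The local time $L_t(X)$ is the limit in probability, as $\eps\searrow0$, of
\[
L_t(X,\eps):=\int_0^t\varphi_\eps(X_s)\,ds,\qquad \varphi_\eps(z):=(2\pi\eps)^{-d/2}\exp\Big(-\frac{|z|^2}{2\eps}\Big).
\]
The drift is thus a Dirac mass at the origin. The equation is of interest when $Hd<1$, since only then does the noise hit points.

For $d=1$ and $H=\frac12$, \eqref{SDE} describes skew Brownian motion. Harrison and Shepp \cite{HS} proved that it has a unique strong solution if $|\alpha|\le1$ and no solution otherwise. In the fractional case, Ba\~nos, Ortiz-Latorre, Pilipenko and Proske \cite{BOPP} constructed a Malliavin differentiable strong solution for all $\alpha$ under the condition $H<\frac1{2(d+2)}$. The theory of distributional drifts of Catellier and Gubinelli \cite{CG}, see also Galeati and Gerencs\'er \cite{GG}, gives strong existence and uniqueness for $H<\frac1{2(d+1)}$. For $d\ge2$ this is, to our knowledge, the best strong result available for \eqref{SDE}.

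Weak solutions are better understood. Butkovsky, L\^e and Mytnik \cite{BLMy} constructed them for all finite measure drifts when $H<\frac1{d+1}$, which is the range suggested by scaling. The theorem of Butkovsky and Mytnik \cite{BM} yields uniqueness in law for $H<\frac1{2d+1}$, within a class of sufficiently regular solutions. For $d=1$, strong well-posedness was obtained for $H\le\frac14$ in \cite{ART} and for $H<\frac{\sqrt{13}-3}2$ in \cite{BLMy}, and \cite{BM} has further strong results within the range $H<\frac13$. We also mention the recent work of Butkovsky, L\^e and Matsuda \cite{BLMa} on drifts which are integrable functions. For drifts in $L^1(\R^d)$ it gives strong well-posedness if $H<\frac1{d+2}$ and $d\le2$, or $H\le\frac1{2d}$ and $d\ge3$.

\medskip
Our aim is to settle existence, uniqueness and Malliavin differentiability for \eqref{SDE} for all values of the parameters. For every $d\ge1$, $x\in\R^d$ and $\alpha\neq0$ we prove the following.
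\begin{itemize}
\item If $H<\frac1{d+1}$, there is a strong solution, and every weak solution coincides with it (Theorem \ref{thm:exist}).
\item For each $t>0$, this solution $X_t$ is Malliavin differentiable if and only if $H<\frac1{d+2}$ (Theorem \ref{thm:mall}).
\item If $\frac1{d+1}\le H<\frac1d$ and $(d,H)\neq(1,\frac12)$, there is no weak solution (Theorem \ref{thm:none}).
\end{itemize}
So the conclusion of the main theorem of \cite{BOPP} holds exactly for $H<\frac1{d+2}$, and strong existence extends to $H<\frac1{d+1}$. At $H=\frac1{d+1}$ the equation is scale invariant, and one might expect solutions for small $|\alpha|$, as in \cite{HS}. The third statement shows that there are none when $d\ge2$. The degenerate range $Hd\ge1$ is covered by Remark \ref{rem:deg}.

Our arguments use that the drift has a fixed direction, and we make no claim about general vector-valued measures. The basic tool is It\^o's formula for the conditional expectations of the noise, an idea found in Viens and Zhang \cite{VZ} and, in discrete form, in L\^e's stochastic sewing \cite{Le}. A transformation of Zvonkin type \cite{Zv} and Le Gall's local time argument \cite{LG} show that solutions with \emph{different} values of $\alpha$ are ordered. This gives uniqueness for all but countably many $\alpha$, and scaling removes the exceptions. Malliavin differentiability follows from a bound on the $p$-variation, $p<2$, of the integrated gradient of the drift; bounds of this kind are also central in \cite{BLMa}. For $H\ge\frac1{d+2}$ we show that the local time of a solution reveals the direction of time, which rules out differentiability. The critical case rests on the reflection positivity of fractional Brownian motion \cite{JNO}, in the form of the decomposition of Lei and Nualart \cite{LN}.

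\medskip
Section 2 fixes the framework. Section 3 contains the It\^o formula and a priori bounds, and Section 4 studies local times. Strong existence and uniqueness are proved in Section 5, Malliavin differentiability is treated in Section 6, and non-existence in Section 7. Some standard facts are collected in the Appendix.

\section{Framework}

We write $B=B^H$ and denote the first coordinate of $z\in\R^d$ by $z^{(1)}$. Constants $C,c>0$ depend only on $d,H,T,\alpha$ and on the quantities shown as subscripts.

\subsection{Gaussian kernels}
For $w>0$ and $m=0,1,2$ we have
\begin{gather}
|\nabla^m\varphi_w|\le Cw^{-m/2}\varphi_{2w}\le Cw^{-(d+m)/2},\label{G1}\\
|\nabla\varphi_w(z)-\nabla\varphi_w(z')|\le C|z-z'|^{1/2}w^{-3/4}\big(\varphi_{2w}(z)+\varphi_{2w}(z')\big).\label{G2}
\end{gather}
To get \eqref{G2}, use \eqref{G1} if $|z-z'|\ge\sqrt w$ and the mean value theorem otherwise.

\subsection{Fractional Brownian motion}
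Let $W$ be a two-sided $d$-dimensional Brownian motion. We use the Mandelbrot--Van Ness representation
\[
B_t=\int_\R\big(K(t-r)-K(-r)\big)\,dW_r,\quad t\in\R,\qquad K(u):=c_Hu^{H-1/2}1_{\{u>0\}}.
\]
Let $(\F_t)_{t\ge0}$ be a filtration satisfying the usual conditions, such that $(W_r)_{r\le0}$ is $\F_0$-measurable and $(W_t)_{t\ge0}$ is an $(\F_t)$-Brownian motion. Write $E_s=E[\,\cdot\,|\F_s]$. For $0\le s\le t$,
\begin{equation}\label{split}
B_t=E_sB_t+\int_s^tK(t-r)\,dW_r .
\end{equation}
The last term is independent of $\F_s$ and has covariance $v(t-s)I_d$, where $v(u):=c_H^2u^{2H}/(2H)$. We take a jointly continuous version of $E_sB_t$. If $A$ is a continuous, adapted, integrable increasing process and $G$ is bounded and measurable, then
\begin{equation}\label{proj}
E_s\int_s^TG_r\,dA_r=E_s\int_s^TE_r[G_r]\,dA_r,
\end{equation}
where $E_r[G_r]$ is the optional projection. Below it is always computed from \eqref{split}, which remains valid at stopping times by the strong Markov property of $W$.

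Let $H<\frac12$. If $h$ is smooth and $h(0)=0$, then $h$ lies in the Cameron--Martin space, so $B+h$ and $B$ have equivalent laws on $[0,T]$, see \cite{NO}. We denote by $D$ the Malliavin derivative with respect to $B|_{[0,T]}$, normalized by $DB_s=1_{[0,s]}I_d$, and by $\D^{1,q}$ its Sobolev spaces. These are also the Sobolev spaces of the Brownian motion in the Volterra representation of $B$, which are used in \cite{BOPP}; see \cite[Chapter 5]{Nu}. The derivative takes values in the Hilbert space $\mathcal H$ with norm
\begin{equation}\label{Hnorm}
\|g\|^2_{\mathcal H}=\frac{H(1-2H)}2\iint_{\R^2}\frac{|g(r)-g(s)|^2}{|r-s|^{2-2H}}\,dr\,ds ,
\end{equation}
where $g$ is extended by zero outside $[0,T]$. (It suffices to check \eqref{Hnorm} on indicators of intervals.)

\subsection{Solutions}\label{sec:sol}
\begin{defn}\label{def}
A \emph{weak solution} is a pair $(X,B)$ of continuous processes on $[0,T]$, with $B$ a fractional Brownian motion, such that for every $t$:
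\begin{itemize}
\item[(a)] $X|_{[0,t]}$ and $B$ are conditionally independent given $B|_{[0,t]}$;
\item[(b)] $L_t(X,\eps)$ converges in probability to a limit $L_t(X)$, and \eqref{SDE} holds.
\end{itemize}
It is \emph{strong} if $X$ is adapted to the augmented filtration of $B$.
\end{defn}
Condition (a) holds whenever $X$ is adapted to a filtration for which $B$ is a fractional Brownian motion in the usual sense of \cite{NO}. No regularity or integrability of $L(X)$ is assumed.

The case $\alpha=0$ is trivial, so let $\alpha\ne0$. The law of $B$ and the kernels $\varphi_\eps$ are invariant under orthogonal maps. We may therefore replace $\alpha\boldsymbol 1_d$ by $a\e$, where $a=|\alpha|\sqrt d$ and $\e=(1,0,\dots,0)$. The equation and its approximation become
\begin{align}
X&=x+B+A\e,& A_t&=aL_t(X),\label{eqA}\\
X^\eps&=x+B+A^\eps\e,& A^\eps_t&=a\int_0^t\varphi_\eps(X^\eps_s)\,ds.\label{eqeps}
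\end{align}
We also call $A$ a solution, with \emph{data} $(x,a)$. Equation \eqref{eqeps} is an ODE with a smooth bounded coefficient, and it has a unique solution for every continuous path $B$.

Let $Q(B,\cdot)$ be the conditional law of a weak solution $A$ given $B$. We always realize the solution by constructing $B$ from $W$ as above and then drawing $A$ from $Q(B,\cdot)$. Several solutions are drawn independently given $W$. By (a), $W$ remains a Brownian motion in the filtration generated by $W$ and these solutions. This is the filtration $(\F_t)$ we work with.

\begin{lem}\label{lem:basic}
Let $A$ be a weak solution.
\begin{itemize}
\item[(i)] $A$ is nondecreasing, $A_0=0$, and $aL(X,\eps)\to A$ uniformly on $[0,T]$ in probability.
\item[(ii)] The measure $dA$ is carried by $\{t:X_t=0\}$, and $A_t-A_s\le\sup_{r,r'\in[s,t]}|B_r-B_{r'}|$. In particular $A_T$ has moments of all orders.
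\item[(iii)] If $Hd<1$, then $P(A_t>0)>0$ for every $t\in(0,T]$.
\end{itemize}
\end{lem}
\begin{proof}
Part (i) holds because the approximations are nondecreasing and the limit is continuous. On a compact interval where $X\neq0$ we have $\varphi_\eps(X)\to0$ uniformly, so $A$ is constant there. If $A_t>A_s$, let $r$ and $r'$ be the first and last zeros of $X$ in $[s,t]$. Then $A_t-A_s=A_{r'}-A_r=|B_{r'}-B_r|$, which gives (ii).

By \eqref{split}, $E_s\varphi_\eps(x+B_r)\le C(r-s)^{-Hd}$. So for $Hd<1$ the variables $L_t(x+B,\eps)$ are bounded in $L^2$, by Lemma \ref{lem:kh}. Their means converge to $\int_0^t\varphi_{s^{2H}}(x)\,ds>0$. Hence they do not tend to zero in probability, which excludes $A_t=0$ a.s.
\end{proof}

\section{An It\^o formula and a priori estimates}

From here until the end of Section 6 we assume $H<\frac1{d+1}$. We denote by $A$ either a weak solution or one of the approximations \eqref{eqeps}, and all constants are uniform over these. Set
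\[
X_{r,t}:=x+E_rB_t+A_r\e,\qquad 0\le r\le t\le T,
\]
so that $X_{t,t}=X_t$.

\begin{lem}\label{lem:ito}
Let $\eps>0$ and $w(u):=\eps+v(u)$. For $0\le s\le s'\le t\le T$,
\begin{equation}\label{ito}
\begin{split}
\varphi_{w(t-s')}(X_{s',t})=\varphi_{w(t-s)}(X_{s,t})&+\int_s^{s'}K(t-r)\nabla\varphi_{w(t-r)}(X_{r,t})\cdot dW_r\\
&+\int_s^{s'}\partial_1\varphi_{w(t-r)}(X_{r,t})\,dA_r .
\end{split}
\end{equation}
The same holds with $\varphi$ replaced by a translate or a partial derivative of $\varphi$.
\end{lem}
\begin{proof}
The process $r\mapsto X_{r,t}$ is a continuous semimartingale with differential $K(t-r)\,dW_r+\e\,dA_r$. Apply It\^o's formula. The second order term cancels the time derivative, because $w'=K^2$ and $\partial_w\varphi_w=\frac12\Delta\varphi_w$.
\end{proof}

\begin{prop}\label{prop:apriori}
For $0\le s\le r\le t\le T$ with $s<t$, all $w>v(t-r)$, $z\in\R^d$ and $n\ge1$,
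\begin{align}
E_s\varphi_w(X_{r,t}-z)&\le C(t-s)^{-Hd},\label{dens}\\
E_s(A_t-A_s)^n&\le C_n(t-s)^{n(1-Hd)}.\label{mom}
\end{align}
\end{prop}
\begin{proof}
Fix $s$ and $\Gamma\in\F_s$, and consider the finite measure $m(dq):=E[1_\Gamma\,dA_q]$ on $[s,T]$. Formula \eqref{ito} with $\eps=w-v(t-r)$ and $s'=r$, together with \eqref{G1}, gives
\[
E[1_\Gamma\varphi_w(X_{r,t}-z)]\le g(t):=CP(\Gamma)(t-s)^{-Hd}+C\int_s^t(t-q)^{-H(d+1)}m(dq).
\]
The function $g$ is integrable since $H(d+1)<1$. Take $r=t$ and $z=0$, and integrate over $t$ in a subinterval. This yields $m(dt)\le ag(t)\,dt$, directly for \eqref{eqeps} and by Fatou's lemma for a weak solution. Therefore
\[
g(t)\le CP(\Gamma)(t-s)^{-Hd}+C\int_s^t(t-q)^{-H(d+1)}g(q)\,dq .
\]
Iterating this inequality (the singular Gronwall lemma) gives $g(t)\le CP(\Gamma)(t-s)^{-Hd}$. This proves \eqref{dens}, and \eqref{mom} for $n=1$. Lemma \ref{lem:kh} gives \eqref{mom} for all $n$.
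\end{proof}

\section{Local times of the solutions and their properties}

We first show that the local time does not depend on the mollifier. For later use we allow an oscillating weight. For a function or measure $f$ on $\R^d$ put
\[
[f]:=\int_{\R^d}|\hat f(\xi)|(1+|\xi|)^{1-1/H}\,d\xi .
\]
The weight in this integral is integrable exactly when $H<\frac1{d+1}$.

\begin{lem}\label{lem:L2}
Let $\eta$ be a continuous adapted real process such that each $\eta_r$ is a Wiener integral with respect to $W$, of variance at most $M$. For every Schwartz function $f$ and $t\le T$,
\[
E\Big|\int_0^tf(X_r)e^{\ii\eta_r}\,dr\Big|^2\le C_M\|f\|_{L^1}[f].
\]
\end{lem}
\begin{proof}
For $q\le r$, the conditional variance of $\xi\cdot B_r+\eta_r$ given $\F_q$ is at least $\frac12v(r-q)|\xi|^2-M$. By Fourier inversion, for $\F_q$-measurable $y$ and $m\in\{0,1\}$,
\[
\int_q^t\big|E_q[\partial_1^mf(y+B_r)e^{\ii\eta_r}]\big|\,dr\le C_M\int_0^T\!\!\int_{\R^d}|\xi|^m|\hat f(\xi)|e^{-v(u)|\xi|^2/4}\,d\xi\,du\le C_M[f].
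\]
Combine this with the chain rule
\[
f(X_r)=f(x+B_r+A_s\e)+\int_s^r\partial_1f(x+B_r+A_q\e)\,dA_q
\]
and with \eqref{proj} and \eqref{mom}. We obtain $|E_s\int_s^tf(X_r)e^{\ii\eta_r}dr|\le C_M[f]$. Expanding the square and conditioning on the earlier time, we see that the left-hand side in the lemma is at most $C_M[f]\int_0^tE|f(X_s)|\,ds$. Finally, \eqref{dens} with $w\searrow0$ gives $E|f(X_s)|\le C\|f\|_{L^1}s^{-Hd}$.
\end{proof}

\begin{cor}\label{cor:moll}
Let $A$ be a weak solution, $\eta$ as above, $g$ a Schwartz probability density and $g_\rho(z):=\rho^{-d/2}g(z/\sqrt\rho)$. Then
\[
E\Big|\int_0^te^{\ii\eta_r}\,dA_r-a\int_0^te^{\ii\eta_r}g_\rho(X_r)\,dr\Big|^2\le C_M[\delta_0-g_\rho],
\]
and the right-hand side tends to $0$ as $\rho\searrow0$.
\end{cor}
\begin{proof}
Apply Lemma \ref{lem:L2} to $f=\varphi_\eps-g_\rho$. Let $\eps\searrow0$, using Lemma \ref{lem:basic}(i), Fatou's lemma and dominated convergence.
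\end{proof}

Next we consider the gradient of the smoothed local time,
\[
R^\eps_t:=\int_0^t\nabla\varphi_\eps(X_r)\,dr .
\]
Let $0\le s\le s_0<s_1\le T$, $\tau=s_1-s_0$ and $w(u)=\eps+v(u)$. Lemma \ref{lem:ito} and the stochastic Fubini theorem give $R^\eps_{s_1}-R^\eps_{s_0}=I_1+I_2+I_3$, where
\begin{equation}\label{I123}
\begin{split}
I_1&=\int_0^\tau\nabla\varphi_{w(u)}(X_{s_0,s_0+u})\,du,\\
I_2&=\int_{s_0}^{s_1}\Big(\int_0^{s_1-r}K(u)\nabla^2\varphi_{w(u)}(X_{r,r+u})\,du\Big)dW_r,\\
I_3&=\int_{s_0}^{s_1}\Big(\int_0^{s_1-r}\partial_1\nabla\varphi_{w(u)}(X_{r,r+u})\,du\Big)dA_r .
\end{split}
\end{equation}
By \eqref{G1}, $|I_1|\le C\tau^{1-H(d+1)}$. To estimate $I_2$, write the square of the inner integral as twice an integral over $u<u'$. Bound the factor at $u'$ by its supremum, and the factor at $u$ by \eqref{G1} and \eqref{dens}. Since $K(u')\int_0^{u'}K(u)w(u)^{-1}du\le C$, we get
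\begin{equation}\label{I2}
E_s|I_2|^2\le C\int_{s_0}^{s_1}(r-s)^{-Hd}\,dr\int_0^\tau w(u)^{-1-d/2}\,du .
\end{equation}
The last integral stays bounded as $\eps\searrow0$ exactly when $H<\frac1{d+2}$. The next two results describe the two regimes.

\begin{prop}\label{prop:pvar}
If $H<\frac1{d+2}$, there is $p\in(1,2)$ such that, for all $\mu>0$ and $\eps>0$,
\[
E\exp\big(\mu\|R^\eps\|_{p\text{-var};[0,T]}\big)\le C_\mu .
\]
\end{prop}
\begin{proof}
Put $\beta:=1-H(d+2)>0$. Divide $[s,t]$ into $2^n$ intervals of length $\tau$ and apply \eqref{I123} on each. On the interval with $s_0=s+k\tau$, \eqref{G1} and \eqref{dens} give
\[
E_s|I_1|^2\le C\tau^{1-H(d+1)}\int_0^\tau u^{-H}(k\tau+u)^{-Hd}\,du\le C\tau^{1+\beta}\big((k+1)\tau\big)^{-Hd}.
\]
Moreover $|I_3|\le C\tau^\beta(A_{s_1}-A_{s_0})$. Summing over $k$, and using \eqref{I2} and \eqref{mom}, we find
\[
E_s\sum_{k<2^n}|R^\eps_{s+(k+1)\tau}-R^\eps_{s+k\tau}|^2\le C\tau^\beta .
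\]
Choose $p\in(1,2)$ with $\frac1p-\frac12<\frac\beta2$. By Lemma \ref{lem:dyadic} and H\"older's inequality,
\[
E_s\|R^\eps\|_{p\text{-var};[s,t]}\le C\sum_{n\ge0}2^{n(1/p-1/2)}\big(2^{-n}(t-s)\big)^{\beta/2}\le C(t-s)^{\beta/2}.
\]
The process $V_t:=\|R^\eps\|_{p\text{-var};[0,t]}$ is continuous, adapted and nondecreasing, and $V_t-V_s\le\|R^\eps\|_{p\text{-var};[s,t]}$. Now apply Lemma \ref{lem:kh}.
\end{proof}

\begin{prop}\label{prop:skew}
Let $\frac1{d+2}\le H<\frac1{d+1}$ and let $A$ be a weak solution. Put
\[
\Lambda_\eps:=-\int_0^1\partial_1^2\varphi_{\eps+u^{2H}}(0)\,du=(2\pi)^{-d/2}\int_0^1(\eps+u^{2H})^{-1-d/2}\,du .
\]
Then for every $t\in(0,T]$, as $\eps\searrow0$,
\[
\Lambda_\eps^{-1}\int_0^t\partial_1\varphi_\eps(X_r)\,dr\longrightarrow-A_t\quad\text{in }L^1(\Omega).
\]
\end{prop}
\begin{proof}
Note that $\Lambda_\eps\to\infty$. Use \eqref{I123} on $[0,t]$. We have $|I_1|\le C$ and, by \eqref{I2}, $E|I_2|^2\le C\Lambda_\eps$ for $\eps\le1$. So only $I_3$ matters. On the support of $dA$ we have $X_r=0$, and hence
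\[
X_{r,r+u}=\zeta^u_r:=E_rB_{r+u}-B_r=\int_{-\infty}^r\big(K(r+u-q)-K(r-q)\big)\,dW_q .
\]
The process $\zeta^u$ is stationary and Gaussian, with $\zeta_r^u\sim\mathcal N(0,(u^{2H}-v(u))I_d)$. The law of $(u^{-H}\zeta^u_{ur})_r$ does not depend on $u$. Its covariance tends to zero at infinity, because it is a moving average with a square integrable kernel.

For $\xi\in\R^d$ put $\eta_r:=u^{-H}\xi\cdot\zeta^u_r$ and $\chi_r:=e^{\ii\eta_r}-Ee^{\ii\eta_r}$. We claim that for every $M$
\begin{equation}\label{lln}
\lim_{u\searrow0}\ \sup_{|\xi|\le M}E\Big|\int_0^{t-u}\chi_r\,dA_r\Big|=0 .
\end{equation}
By Corollary \ref{cor:moll}, applied with $\eta$ and with $0$, we may replace $dA_r$ by $a\varphi_\rho(X_r)\,dr$ for a small fixed $\rho$. The error is small uniformly in $u$ and $|\xi|\le M$. Since $\varphi_\rho(X)$ is bounded and continuous, we may then replace it by a bounded step process on a fixed grid. Finally, for $0\le r_1<r_2\le t$,
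\[
E\Big|\int_{r_1}^{r_2}\chi_r\,dr\Big|^2\le\int_0^t\!\!\int_0^t|\Cov(\eta_r,\eta_{r'})|\,dr\,dr'\longrightarrow0
\]
uniformly in $|\xi|\le M$. This proves \eqref{lln}.

Now use the Fourier representation
\[
\partial_1^2\varphi_w(z)=-(2\pi)^{-d}w^{-1-d/2}\int_{\R^d}(\xi^{(1)})^2e^{-|\xi|^2/2}e^{\ii\xi\cdot z/\sqrt w}\,d\xi .
\]
We have $w(u)^{-1/2}\le Cu^{-H}$ and $E\,\partial_1^2\varphi_{w(u)}(\zeta^u_r)=\partial_1^2\varphi_{\eps+u^{2H}}(0)$. So \eqref{lln} and the continuity of $A$ give
\[
E\Big|\int_0^{t-u}\partial_1^2\varphi_{w(u)}(\zeta^u_r)\,dA_r-\partial_1^2\varphi_{\eps+u^{2H}}(0)A_t\Big|\le\varrho(u)\,w(u)^{-1-d/2},
\]
where $\varrho$ is bounded, independent of $\eps$, and $\varrho(0+)=0$. Integration over $u\in(0,t)$ yields $E|I_3^{(1)}+\Lambda_\eps A_t|=o(\Lambda_\eps)$.
\end{proof}

\section{Existence of strong solutions}

Here is the first main result.

\begin{thm}\label{thm:exist}
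Let $d\ge1$ and $H<\frac1{d+1}$. For all $\alpha\in\R$ and $x\in\R^d$, equation \eqref{SDE} has a strong solution $X$. Every weak solution with the same noise coincides with $X$ almost surely. Moreover, $E\sup_{t\le T}|X^\eps_t-X_t|^q\to0$ as $\eps\searrow0$, for all $q\in[1,\infty)$.
\end{thm}

We proceed in three steps.
\begin{enumerate}
\item Limit points of the approximations \eqref{eqeps} are weak solutions. This is known from \cite{BLMy}; we include the short proof in our setting.
\item Weak solutions with different values of $a$ are ordered.
\item Consequently uniqueness holds for all but countably many $a$. Scaling and the Cameron--Martin theorem extend it to all $a$.
\end{enumerate}

\begin{lem}\label{lem:weak}
The laws of $(A^\eps,B)$ are tight, and every limit point as $\eps\searrow0$ is the law of a weak solution.
\end{lem}
\begin{proof}
Tightness follows from \eqref{mom}. Let $(A,B)$ be a limit point and $X=x+B+A\e$. Condition (a) of Definition \ref{def} says that
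\[
E\big[f(A|_{[0,t]})g(B)\big]=E\big[f(A|_{[0,t]})\,E[g(B)\mid B|_{[0,t]}]\big]
\]
for bounded continuous $f$ and bounded measurable $g$. It passes to the limit, since the law of $B$ is fixed and measurable functions of $B$ can be approximated in $L^1$ by continuous ones. By Lemma \ref{lem:L2}, $E|A^\eps_t-aL_t(X^\eps,\rho)|^2\le C[\varphi_\eps-\varphi_\rho]$. In the limit we get $E|A_t-aL_t(X,\rho)|^2\le C[\delta_0-\varphi_\rho]$, which gives (b).
\end{proof}

\begin{prop}\label{prop:comp}
Let $0<a<\tilde a$. Let $A$ and $\tilde A$ be weak solutions with data $(x,a)$ and $(x,\tilde a)$, realized as in Section \ref{sec:sol}. Then $A\le\tilde A$ on $[0,T]$ almost surely.
\end{prop}
\begin{proof}
Constants in this proof may also depend on $\tilde a$. Put $\delta:=\frac12(1-a/\tilde a)\in(0,\frac12)$. On an interval $[s_0,s_1]$ define
\begin{align*}
U_r(y)&:=\int_0^{s_1-r}\varphi_{v(u)}(x+E_rB_{r+u}+y\e)\,du,\qquad y\in\R,\\
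V_r&:=\int_0^{s_1-r}K(u)\nabla\varphi_{v(u)}(X_{r,r+u})\,du,
\end{align*}
and define $\tilde V$ in the same way from $\tilde X$. By \eqref{G1}, $|U_r'|\le C(s_1-s_0)^{1-H(d+1)}$. We take $s_1-s_0$ so small that $a|U_r'|\le\delta$. By induction over consecutive intervals, it is enough to show that $A_{s_0}\le\tilde A_{s_0}$ implies $A\le\tilde A$ on $[s_0,s_1]$.

By \eqref{G1} and \eqref{dens}, for all $\eps\ge0$,
\begin{equation}\label{L2bd}
\Big(\int_0^{T-u}E\,\varphi_{2\eps+2v(u)}(X_{r,r+u})^2\,dr\Big)^{1/2}\le Cu^{-Hd/2}.
\end{equation}
Apply \eqref{ito} between $s_0$ and $s\wedge t$, integrate over $t\in[s_0,s_1]$, and let $\eps\searrow0$. We obtain
\begin{equation}\label{zv}
L_s(X)-L_{s_0}(X)+U_s(A_s)=U_{s_0}(A_{s_0})+\int_{s_0}^sV_r\cdot dW_r+\int_{s_0}^sU_r'(A_r)\,dA_r .
\end{equation}
The terms involving $U$ converge by dominated convergence. The stochastic integrands converge in $L^2(dr\otimes P)$ by Minkowski's inequality, \eqref{L2bd} and dominated convergence in $u$, since $K(u)u^{-H}u^{-Hd/2}$ is integrable. Formula \eqref{zv} also holds for $\tilde A$.

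Set $Z_s:=A_s-\tilde A_s+aU_s(A_s)-aU_s(\tilde A_s)$. Then $Z$ has the sign of $A-\tilde A$, and $|Z|\ge(1-\delta)|A-\tilde A|$. Since $A=aL(X)$ and $\tilde A-aL(\tilde X)=2\delta\tilde A$, \eqref{zv} gives
\[
dZ_r=a(V_r-\tilde V_r)\cdot dW_r+aU_r'(A_r)\,dA_r-\big(aU_r'(\tilde A_r)+2\delta\big)\,d\tilde A_r .
\]
As a measure, the finite variation part is at most $\delta\,d(A-\tilde A)$.

By \eqref{G2}, $|V_r-\tilde V_r|\le|A_r-\tilde A_r|^{1/2}G_r$, where
\[
G_r:=C\int_0^{s_1-r}u^{-(1+H)/2}\big(\varphi_{2v(u)}(X_{r,r+u})+\varphi_{2v(u)}(\tilde X_{r,r+u})\big)\,du .
\]
By \eqref{L2bd}, the norm of $G$ in $L^2(dr\otimes P)$ is at most $C\int_0^Tu^{-(1+H(d+1))/2}du$, which is finite. Hence $\int1_{\{Z>0\}}Z^{-1}d\langle Z\rangle<\infty$, and the semimartingale local time of $Z$ at $0$ vanishes by Lemma \ref{lem:known}(i). Since $Z_{s_0}\le0$, Tanaka's formula gives
\[
(1-\delta)E(A_s-\tilde A_s)^+\le EZ_s^+\le\delta E\int_{s_0}^s1_{\{A>\tilde A\}}\,d(A-\tilde A)=\delta E(A_s-\tilde A_s)^+ .
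\]
As $\delta<\frac12$, it follows that $A_s\le\tilde A_s$.
\end{proof}

Call the data $(x,a)$ \emph{good} if for every $T$ there is a measurable map $\Phi$ such that every weak solution on $[0,T]$ satisfies $A=\Phi(B)$ a.s.

\begin{prop}\label{prop:good}
All data $(x,a)\in\R^d\times(0,\infty)$ are good.
\end{prop}
\begin{proof}
Fix $x$ and $T$. Let $m(a)$ be the supremum of $E\int_0^TA_t\,dt$ over all weak solutions with data $(x,a)$. By Lemmas \ref{lem:weak} and \ref{lem:basic}(ii) and Proposition \ref{prop:comp}, $m$ is finite and nondecreasing. Let $a$ be a continuity point of $m$, and let $A,\bar A$ be weak solutions with data $(x,a)$. Both lie between two solutions with data $(x,a-\delta)$ and $(x,a+\delta)$. Hence
\[
E\int_0^T|A_t-\bar A_t|\,dt\le m(a+\delta)-m(a-2\delta)\longrightarrow0\qquad(\delta\searrow0).
\]
So $A=\bar A$. As they are conditionally independent, their conditional laws given $B$ are one and the same Dirac mass. Letting $T$ run through the rationals, we conclude that for each $x$ the data $(x,a)$ are good for all but countably many $a$.

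Put $\theta:=\frac1H-d-1>0$ and let $\lambda>0$. If $X$ is a solution with data $(x,a)$, then $X^\lambda_t:=\lambda X_{\lambda^{-1/H}t}$ satisfies $L_t(X^\lambda)=\lambda^{1/H-d}L_{\lambda^{-1/H}t}(X)$. So it is a solution with data $(\lambda x,\lambda^{-\theta}a)$, driven by the rescaled noise. Thus $(\lambda x,a)$ is good if and only if $(x,\lambda^\theta a)$ is good. For fixed $(x,a)$, this holds for all but countably many $\lambda$. The case $x=0$ follows.

If $x\neq0$, we obtain a point $y$ with $|x-y|<|x|/2$ such that $(y,a)$ is good. Let $\Phi^y$ be its solution map, and let $A$ be a weak solution with data $(x,a)$. For $\delta\in(0,T)$ take a smooth path $h$ in the segment from $0$ to $x-y$, with $h(0)=0$ and $h=x-y$ on $[\delta,T]$. The process $B+h$ is a fractional Brownian motion under an equivalent measure whose density is a function of $B$. This change of measure does not affect the conditional law of $A$ given $B$.

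Let $\Gamma_\delta:=\{\sup_{t\le\delta}|B_t|<|x|/2\}$. On this event neither $x+B$ nor $y+B+h$ vanishes on $[0,\delta]$, so $A$ and $\Phi^y(B+h)$ are both zero on $[0,\delta]$. On $[\delta,T]$ we have $x+B=y+B+h$. Therefore $1_{\Gamma_\delta}A+1_{\Gamma_\delta^c}\Phi^y(B+h)$ is, under the new measure, a weak solution with data $(y,a)$ driven by $B+h$. It follows that $A=\Phi^y(B+h)$ on $\Gamma_\delta$. The right-hand side does not depend on the choice of $A$, and $P(\Gamma_\delta)\to1$ as $\delta\searrow0$. So $(x,a)$ is good.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
By Lemma \ref{lem:weak} and Proposition \ref{prop:good}, a weak solution exists and every weak solution equals $\Phi(B)$. By condition (a), $\Phi(B)|_{[0,t]}$ is then a function of $B|_{[0,t]}$, so the solution is strong. Moreover $(A^\eps,B)\to(\Phi(B),B)$ in law. Approximating $\Phi$ in probability by continuous maps, we deduce that $A^\eps\to\Phi(B)$ in probability. The bound \eqref{mom} upgrades this to convergence in $L^q$.
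\end{proof}

\section{Malliavin differentiability}

\begin{thm}\label{thm:mall}
Let $H<\frac1{d+1}$, $\alpha\neq0$, $x\in\R^d$ and $t\in(0,T]$, and let $X$ be the solution of \eqref{SDE}.
\begin{itemize}
\item[(i)] If $H<\frac1{d+2}$, then $X_t\in\D^{1,q}$ for every $q\in[1,\infty)$.
\item[(ii)] If $H\ge\frac1{d+2}$, then $X_t\notin\D^{1,1}$.
\end{itemize}
\end{thm}

\begin{proof}[Proof of (i)]
Let $R:=\int_0^\cdot\nabla\varphi_\eps(X^\eps_r)\,dr$ and $V:=\|R\|_{p\text{-var};[0,T]}$, with $p$ from Proposition \ref{prop:pvar}. Differentiating the scalar ODE \eqref{eqeps} with respect to the path $B$ gives $DA^\eps_t=g$, where
\[
g(r)=a\,1_{[0,t]}(r)\int_r^t\exp\big(aR^{(1)}_t-aR^{(1)}_s\big)\,dR_s .
\]
Since $p<2$, Young's inequality gives $\|g\|_{2\text{-var};\R}\le\|g\|_{p\text{-var};\R}\le Ce^{CV}$. For $u>0$,
\[
\int_\R|g(r+u)-g(r)|^2dr=\int_0^u\sum_{k\in\mathbb Z}|g(r+(k+1)u)-g(r+ku)|^2dr\le u\|g\|^2_{2\text{-var};\R},
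\]
and the same integral is at most $4T\|g\|_\infty^2$. So \eqref{Hnorm} gives $\|DA^\eps_t\|_{\mathcal H}\le Ce^{CV}$. By Proposition \ref{prop:pvar}, $A^\eps_t$ is bounded in $\D^{1,q}$ for every $q>1$. Since $A^\eps_t\to A_t$ in $L^q$, weak compactness gives $A_t\in\D^{1,q}$.
\end{proof}

For part (ii) we compare the solution with solutions of the time-reversed equation. Proposition \ref{prop:skew} tells the two kinds of paths apart. This forces the terminal values of the solution, under a family of shifts of the noise, into a null set.

Let $\frac1{d+2}\le H<\frac1{d+1}$ and $0<t_1<t_2<t$. Take a smooth function $h\ge0$ with $h=0$ on $[0,t_1]$ and $h=1$ on $[t_2,T]$. For $\lambda\in\R$ put $A^{[\lambda]}:=\Phi(B+\lambda h\e)$. By the Cameron--Martin theorem, almost sure statements and convergence in probability carry over from $B$ to $B+\lambda h\e$.

\begin{lem}\label{lem:null}
Almost surely there is a Lebesgue null set $\mathcal N\subset\R$ such that $\lambda+A^{[\lambda]}_t\in\mathcal N$ for almost every $\lambda$ with $A^{[\lambda]}_t>A^{[\lambda]}_{t_2}$.
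\end{lem}
\begin{proof}
Consider on $[t_2,t]$ the scalar ODE
\begin{equation}\label{ode}
\dot y_s=a\varphi_\eps(x+B_s+y_s\e),
\end{equation}
and for a continuous path $y$ put
\[
\Sigma_\eps(y):=\Lambda_\eps^{-1}\int_{t_2}^t\partial_1\varphi_\eps(x+B_s+y_s\e)\,ds .
\]
Let $y^\lambda:=\lambda+A^{[\lambda]}$ on $[t_2,t]$. By Theorem \ref{thm:exist}, $y^\lambda$ is a uniform limit in probability of solutions of \eqref{ode}. By Proposition \ref{prop:skew},
\begin{equation}\label{fwd}
\Sigma_\eps(y^\lambda)\longrightarrow-(y^\lambda_t-y^\lambda_{t_2})\quad\text{in probability.}
\end{equation}

For $z\in\R$, let $\check y^{z,\eps}$ solve \eqref{ode} with terminal value $z$ at time $t$. The process
\[
s\mapsto-\big(x+B_{t-s}+\check y^{z,\eps}_{t-s}\e\big),\qquad 0\le s\le t-t_2,
\]
solves \eqref{eqeps} with initial point $\check x:=-(x+B_t+z\e)$ and with the fractional Brownian motion $\check B_s:=B_t-B_{t-s}$ as noise. A Cameron--Martin shift by $h$ in any coordinate moves that coordinate of $B_t$ and leaves $\check B$ unchanged. So the conditional law of $\check x$ given $\check B$ is a nondegenerate Gaussian law. The law of $(\check x,\check B)$ is therefore absolutely continuous with respect to the product of the standard Gaussian measure on $\R^d$ and the law of $\check B$.

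Theorem \ref{thm:exist} and Proposition \ref{prop:skew} hold for every deterministic initial point. By Fubini's theorem the convergences in them hold in measure on this product space, and hence in probability for $(\check x,\check B)$. Thus $\check y^{z,\eps}$ converges uniformly in probability to a nondecreasing path $\check y^z$. Since $\partial_1\varphi_\eps$ is odd,
\begin{equation}\label{bwd}
\Sigma_\eps(\check y^z)\longrightarrow\check y^z_t-\check y^z_{t_2}\ge0\quad\text{in probability.}
\end{equation}

Choose a sequence $\eps_n\searrow0$ along which, almost surely, all these convergences hold for almost every $\lambda$ and almost every $z$. Fix such a sample point and discard the exceptional $\lambda$ and $z$. Solutions of \eqref{ode} cannot cross, so the remaining paths $y^\lambda$, $\check y^z$ form a totally ordered family. Two distinct members with the same terminal value enclose a nonempty open region of the plane, and regions belonging to different terminal values are disjoint. So only countably many terminal values are shared by distinct members. Let $\mathcal N$ consist of these values and of the discarded $z$.

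If $y^\lambda_t>y^\lambda_{t_2}$, then \eqref{fwd} and \eqref{bwd} show that $y^\lambda$ differs from every remaining $\check y^z$. Hence $y^\lambda_t\in\mathcal N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mall}(ii)]
Suppose that $A_t\in\D^{1,1}$. We have $A^{[\lambda]}=A$ on $[0,t_1]$. By Lemma \ref{lem:known}(iii), there is almost surely a locally absolutely continuous function $f$ with $f(0)=A_t-A_{t_1}$ and $f(\lambda)=A^{[\lambda]}_t-A_{t_1}$ for almost every $\lambda$. In particular $f\ge0$.

Work on the event that $X^{(1)}<0$ on $[t_1,t_2]$, and let $\lambda\le0$. Then $x+B+(\lambda h+A_{t_1})\e$ has a negative first coordinate on $[t_1,t_2]$. By Lemma \ref{lem:basic}(ii), $A^{[\lambda]}$ is constant on $[t_1,t_2]$. For the same reason it is constant on $[t_1,t]$ when $\lambda$ is sufficiently negative, so $f$ vanishes near $-\infty$. By Lemma \ref{lem:null}, $\lambda+A_{t_1}+f(\lambda)\in\mathcal N$ for almost every $\lambda\le0$ with $f(\lambda)>0$. An absolutely continuous function has derivative zero almost everywhere on the preimage of a null set. So on $(-\infty,0]$ we have $f'=-1$ a.e.\ on $\{f>0\}$ and $f'=0$ a.e.\ on $\{f=0\}$. Thus $f$ is nonincreasing there, which forces $f(0)=0$.

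We have shown that $A_t=A_{t_1}$ a.s.\ on the event that $X^{(1)}<0$ on $[t_1,t_2]$. Using all rational $t_1,t_2$, we get $A_t=A_\sigma$, where $\sigma:=t\wedge\inf\{s:X^{(1)}_s<0\}$. Now apply Corollary \ref{cor:moll} with $\eta=0$ and a density $g$ supported in $\{z^{(1)}<0\}$. By monotonicity the convergence is uniform in time, in probability, and so $A_\sigma=0$. Hence $A_t=0$ a.s., contrary to Lemma \ref{lem:basic}(iii).
\end{proof}

\section{Non-existence of solutions}

\begin{thm}\label{thm:none}
Let $\frac1{d+1}\le H<\frac1d$ and $(d,H)\neq(1,\frac12)$. For every $\alpha\neq0$, $x\in\R^d$ and $T>0$, equation \eqref{SDE} has no weak solution.
\end{thm}

By Lemma \ref{lem:basic}(iii), it suffices to show that any weak solution has $A_T=0$ a.s. Above the critical index this is a pathwise fact.

\begin{prop}\label{prop:super}
If $H>\frac1{d+1}$, every weak solution satisfies $A_T=0$ a.s.
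\end{prop}
\begin{proof}
Take $\beta\in(\frac1{d+1},H)$ and let $\Xi$ be the $\beta$-H\"older constant of $B$ on $[0,T]$. For $r>0$ and $1\le k\le A_T/r$ put $t_k:=\inf\{t:A_t=kr\}$. Then $X_{t_k}=0$, so $|B_{t_{k+1}}-B_{t_k}|=r$ and $t_{k+1}-t_k\ge(r/\Xi)^{1/\beta}$. On $[t_k,t_k+(r/\Xi)^{1/\beta}]$ we have $|X|\le2r$. Therefore
\[
L_T(X,r^2)\ge c\,r^{-d}(A_T/r-2)(r/\Xi)^{1/\beta}.
\]
As $r\searrow0$, this tends to infinity on $\{A_T>0\}$. Since $L_T(X,r^2)$ converges in probability, that event is null.
\end{proof}

From now on let $d\ge2$ and $H=\frac1{d+1}$, so that $H<\frac12$. Suppose that $A$ is a weak solution, and extend it to $\R$ as a constant on each side of $[0,T]$. For a path $y$ write
\[
\vartheta_sy:=y(s+\cdot)-y(s),\qquad S_ky:=2^{kH}y(2^{-k}\,\cdot).
\]
For each integer $N\ge1$ we shall test the equation against functionals $F_k$ which look at the noise at time scale $2^{-k}$. The argument has three steps.
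\begin{enumerate}
\item The negative correlations of the noise give $EF_k(B)\ge c\sqrt N$.
\item The equation bounds $E\int F_k(\vartheta_sB)\,dA_s$, for large $k$, independently of $N$.
\item Reflection positivity shows that, on average over $k$, this integral is close to $EA_T\cdot EF_k(B)$.
\end{enumerate}

Put $\kappa:=4\cdot2^{2HN}$, $\eps_k:=2^{-2kH}$, $\psi:=\varphi_1-\varphi_\kappa$, $\psi_k:=\varphi_{\eps_k}-\varphi_{\kappa\eps_k}$ and
\[
\ell(y):=N^{-1/2}\sum_{j=1}^N2^{-jH}y^{(1)}(2^j).
\]
For $k\ge1$ define
\begin{equation}\label{Fk}
\begin{split}
F_k(y)&:=\int_0^1\partial_1\psi_k(y(u))\sin\ell(S_k\vartheta_uy)\,du\\
&\phantom{:}=\int_0^{2^k}\partial_1\psi(S_ky(u))\sin\ell(\vartheta_uS_ky)\,du .
\end{split}
\end{equation}
The second equality is a change of variables and uses $H(d+1)=1$.

For $t\ge1$ we have $0\le\Cov(B^{(1)}_1,B^{(1)}_t)\le1$. So $S_kB^{(1)}(u)$ and $S_{k'}B^{(1)}(u)$ have covariance between $0$ and $u^{2H}2^{-H|k-k'|}$. For finitely supported real sequences $(c_k)_{k\in\mathbb Z}$ it follows that
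\begin{equation}\label{gram}
\Var\Big(\sum_kc_kS_kB^{(1)}(u)\Big)\le Cu^{2H}\sum_kc_k^2 .
\end{equation}
In particular $\Var\ell(B)\le C$, independently of $N$.

\begin{lem}\label{lem:mean}
For $k\ge N$ we have $EF_k(B)\ge c\sqrt N$.
\end{lem}
\begin{proof}
Let
\[
\gamma(u):=-\Cov\big(B^{(1)}_u,\ell(\vartheta_uB)\big)=\frac1{2\sqrt N}\sum_{j=1}^N2^{-jH}\big(u^{2H}+2^{2jH}-(u+2^j)^{2H}\big).
\]
Every term is positive because $2H<1$. For $1\le u\le2^N$, the term with $2^{j-1}\le u\le2^j$ shows that $\gamma(u)\ge cN^{-1/2}u^H$.

For $\rho>0$ and $w=\rho+u^{2H}$, a Gaussian computation gives
\begin{align*}
E\big[\partial_1\varphi_\rho(B_u)\sin\ell(\vartheta_uB)\big]&=e^{-\Var\ell(B)/2}\operatorname{Im}\partial_1\varphi_w(-\ii\gamma(u)\e)\\
&=e^{-\Var\ell(B)/2}(2\pi)^{-d/2}\gamma(u)\,w^{-1-d/2}e^{\gamma(u)^2/(2w)}.
\end{align*}
This is decreasing in $\rho$, so $E[\partial_1\psi(B_u)\sin\ell(\vartheta_uB)]\ge0$ for all $u$. For $1\le u\le2^N$ we have $\kappa+u^{2H}\ge2(1+u^{2H})$, so this expectation is at least $c\gamma(u)u^{-H(d+2)}\ge cN^{-1/2}u^{-1}$. Now integrate over $u$, using \eqref{Fk} and self-similarity.
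\end{proof}

\begin{lem}\label{lem:smooth}
Let $(Z_u)_{u\ge0}$ be a nonzero, continuous, centered, $H$-self-similar Gaussian process with i.i.d.\ components, whose covariance is dominated by that of $B$ as a quadratic form. Put $G_k(y):=EF_k(y+Z)$. Then $|G_k|\le C_{N,Z}$ and
\[
|G_k(y+y')-G_k(y)|\le C_{N,Z}\int_0^\infty(1+u)^{-1-2H}|S_ky'(u)|\,du .
\]
\end{lem}
\begin{proof}
Put $\Psi_u(z):=E[\partial_1\psi(z+Z_u)e^{\ii\ell(\vartheta_uZ)}]$. By \eqref{Fk} and self-similarity,
\[
G_k(y)=\operatorname{Im}\int_0^{2^k}e^{\ii\ell(\vartheta_uS_ky)}\Psi_u(S_ky(u))\,du .
\]
Since $\Var\ell(\vartheta_uZ)\le\Var\ell(B)\le C$, we have $\Var(\xi\cdot Z_u+\ell(\vartheta_uZ))\ge c_Zu^{2H}|\xi|^2-C$. Also $|\hat\psi(\xi)|\le C_N|\xi|^2e^{-|\xi|^2/2}$. Fourier inversion gives
\[
|\Psi_u|+|\nabla\Psi_u|\le C_{N,Z}(1+u)^{-H(d+3)}=C_{N,Z}(1+u)^{-1-2H}.
\]
Both claims follow, because $\ell(\vartheta_uy)$ is a fixed linear combination of $y^{(1)}(u)$ and the $y^{(1)}(u+2^j)$, $j\le N$.
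\end{proof}

\begin{lem}\label{lem:upper}
There is a constant $C$, independent of $N$, such that
\[
\limsup_{k\to\infty}E\int_0^TF_k(\vartheta_sB)\,dA_s\le C .
\]
\end{lem}
\begin{proof}
Let
\[
\sigma=\sigma_k:=T\wedge\inf\{t:L_t(X,\eps_k)+L_t(X,\kappa\eps_k)\ge2L_t(X)+1\}.
\]
By Lemma \ref{lem:basic}, $P(\sigma_k<T)\to0$ and $E[A_T-A_{\sigma_k}]\to0$. The path $\vartheta_sB$ is the sum of an $\F_s$-measurable path and of the independent process $Z_u=\int_s^{s+u}K(s+u-r)\,dW_r$. So Lemma \ref{lem:smooth} gives $|E_sF_k(\vartheta_sB)|\le C_N$. By \eqref{proj}, the part of the integral over $[\sigma_k,T]$ has expectation tending to zero.

On the support of $dA$ we have $B_t-B_s=x+B_t+A_s\e$. Fubini's theorem and the chain rule in $s$ therefore give
\begin{multline*}
\int_0^\sigma F_k(\vartheta_sB)\,dA_s\\
=\int_0^{T+1}\Big(\psi_k(x+B_t+A_{t\wedge\sigma}\e)-\psi_k(x+B_t+A_{(t-1)\wedge\sigma}\e)\Big)\sin\ell(S_k\vartheta_tB)\,dt .
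\end{multline*}
Bound the sine by $1$ and $|\psi_k|$ by $\varphi_{\eps_k}+\varphi_{\kappa\eps_k}$. The first term contributes at most $2A_T/a+1$ on $[0,\sigma]$. On $[\sigma,T+1]$ its expected contribution is at most $C\int_0^{T+1}u^{-Hd}du$, by \eqref{split} at time $\sigma$. The second term has expected absolute value at most $C(t\wedge1)^{-Hd}$, by \eqref{split} at time $(t-1)^+$. Since $EA_T\le C$, the lemma follows.
\end{proof}

We turn to the third step. Let $\tau\in(0,\frac12)$. By condition (a) there is a jointly measurable function $\nu(t,y)\ge0$, depending on $y$ only through $y|_{[0,t]}$, such that
\[
\nu(t,B)=\tau^{-1}E[A_t-A_{t-\tau}\mid B],\qquad t\ge0 .
\]
We take $\nu=0$ for $t>T+1$. Put
\[
J:=\int_0^\infty\nu(t,\vartheta_{-t}B)\,dt .
\]
This is a function of the past $(B_{-u})_{u\ge0}$. By the stationarity of increments, every bounded measurable function $F$ of the future $(B_u)_{u\ge0}$ satisfies
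\begin{equation}\label{palm}
E[JF(B)]=E\int_0^T\Big(\frac1\tau\int_s^{s+\tau}F(\vartheta_tB)\,dt\Big)dA_s .
\end{equation}
In particular $EJ=EA_T$. Let $\check J$ be defined like $J$, from the reflected path $u\mapsto B_{-u}$.

\begin{lem}\label{lem:JJ}
$E[J\check J]\le C\log^{d+1}(1/\tau)$.
\end{lem}
\begin{proof}
For $b>0$ let $B^b_s:=B_{b-s}-B_b$, which is again a fractional Brownian motion. Write $J\check J$ as a double integral over $(t,t')$, shift time by $t$, and set $b=t+t'$. This gives
\[
E[J\check J]=\int_0^{2T+2}\!\!\int_0^bE\big[\nu(t,B)\,\nu(b-t,B^b)\big]\,dt\,db .
\]
Given $B$, draw $A$ from $Q(B,\cdot)$ and, independently, $\tilde A$ from $Q(B^b,\cdot)$. Put $\tilde X:=x+B^b+\tilde A\e$. The inner integral equals $\tau^{-2}E\Pi_b$, where
\[
\Pi_b:=\int_0^b(A_t-A_{t-\tau})(\tilde A_{b-t}-\tilde A_{b-t-\tau})\,dt .
\]
Let $\varpi$ be the largest oscillation of $B$ over subintervals of $[0,b]$ of length at most $2\tau$. By Lemma \ref{lem:basic}(ii), both factors are at most $\varpi$.

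Suppose that both factors are positive at $t$. Then there are $s\in[(t-\tau)^+,t]$ and $\tilde s\in[(b-t-\tau)^+,b-t]$ with $X_s=\tilde X_{\tilde s}=0$. Subtracting, we get $B_b+(A_s-\tilde A_{\tilde s})\e=B_{b-\tilde s}-B_s$. Hence
\begin{equation}\label{meet}
\big|B_b+(A_t-\tilde A_{b-t})\e\big|\le3\varpi .
\end{equation}
Both $A_t$ and $-\tilde A_{b-t}$ are nondecreasing in $t$. So the times $t\in[0,b]$ satisfying \eqref{meet} form an interval $[t_1,t_2]$, with $A_{t_2}-A_{t_1}\le6\varpi$. This interval is empty unless $|B'_b|\le3\varpi$, where $B'$ consists of the last $d-1$ coordinates of $B$. Therefore
\[
\Pi_b\le\varpi\,\tau\,(A_{t_2}-A_{t_1-\tau})1_{\{|B_b'|\le3\varpi\}}\le7\tau\varpi^2\,1_{\{|B'_b|\le3\varpi\}}.
\]
By self-similarity and Fernique's theorem, $P(\varpi>\lambda\tau^H)\le C\tau^{-1}e^{-c\lambda^2}$. With $\varpi_0:=\tau^H\log(1/\tau)$ this gives $E[\varpi^21_{\{\varpi>\varpi_0\}}]\le C\tau$. Consequently
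\[
\tau^{-2}E\Pi_b\le C+C\tau^{-1}\varpi_0^{d+1}b^{-H(d-1)}=C+Cb^{-H(d-1)}\log^{d+1}(1/\tau).
\]
It remains to integrate over $b$.
\end{proof}

\begin{lem}\label{lem:decor}
Fix $N$ and put $\bar F_n:=\frac1n\sum_{k=1}^nF_k$. As $n\to\infty$,
\[
E\int_0^T\bar F_n(\vartheta_sB)\,dA_s-EA_T\cdot E\bar F_n(B)\longrightarrow0 .
\]
\end{lem}
\begin{proof}
Take $\tau:=2^{-3n/H}$. By the first line of \eqref{Fk}, $\bar F_n$ is Lipschitz with constant $C_N2^{2n}$ for the supremum norm on $[0,1+2^N]$. The modulus of continuity of $B$ on $[0,T+2+2^N]$ at scale $\tau$ has $L^2$ norm at most $C_Nn2^{-3n}$. So \eqref{palm} gives
\begin{equation}\label{approx}
\Big|E\int_0^T\bar F_n(\vartheta_sB)\,dA_s-E[J\bar F_n(B)]\Big|\le C_Nn2^{-n}.
\end{equation}

Since $H<\frac12$, the kernel
\[
\tfrac12\big(u^{2H}+r^{2H}-(u+r)^{2H}\big)=c\int_0^\infty(1-e^{-\lambda u})(1-e^{-\lambda r})\lambda^{-1-2H}\,d\lambda
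\]
is positive semidefinite on $[0,\infty)$. Let $Y$ be a centered Gaussian process with i.i.d.\ components having this covariance. Let $Z$ and $\check Z$ be copies of $((B_u-B_{-u})/\sqrt2)_{u\ge0}$, with $Y,Z,\check Z$ independent. Comparing covariances shows that
\[
\big((B_u)_{u\ge0},(B_{-u})_{u\ge0}\big)\overset{law}{=}(Y+Z,\,Y+\check Z).
\]
This is the decomposition of \cite{LN}. In this realization the past and the future are conditionally i.i.d.\ given $Y$. Put $f:=E[J\mid Y]\ge0$ and $\bar G(y):=E\bar F_n(y+Z)$. By Lemma \ref{lem:JJ},
\[
E[J\bar F_n(B)]=E[f\,\bar G(Y)],\qquad Ef=EA_T,\qquad Ef^2=E[J\check J]\le Cn^{d+1}.
\]

Let $y'$ belong to the unit ball of the Cameron--Martin space of $Y$. Inequality \eqref{gram} holds for $Y$ as well, so by duality $\sum_k|S_ky'(u)|^2\le Cu^{2H}$. Lemma \ref{lem:smooth} and the Cauchy--Schwarz inequality in $k$ give
\[
|\bar G(y+y')-\bar G(y)|\le C_Nn^{-1/2}\int_0^\infty(1+u)^{-1-2H}u^H\,du\le C_Nn^{-1/2}.
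\]
Apply Lemma \ref{lem:known}(ii) and H\"older's inequality with $q=4(d+1)$. We obtain
\begin{align*}
\big|E[J\bar F_n(B)]-EA_T\cdot E\bar F_n(B)\big|&\le\|f\|_{L^1}^{1-2/q}\|f\|_{L^2}^{2/q}\,\|\bar G(Y)-E\bar G(Y)\|_{L^q}\\
&\le C_Nn^{1/4}n^{-1/2}.
\end{align*}
Together with \eqref{approx}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:none}]
If $H>\frac1{d+1}$, then $A_T=0$ a.s.\ by Proposition \ref{prop:super}. If $H=\frac1{d+1}$, then $d\ge2$, and Lemmas \ref{lem:mean}, \ref{lem:upper} and \ref{lem:decor} give $c\sqrt N\,EA_T\le C$ for every $N$. So again $A_T=0$ a.s. In both cases this contradicts Lemma \ref{lem:basic}(iii).
\end{proof}

\begin{rem}\label{rem:deg}
Let $Hd\ge1$ and $\alpha\ne0$. By Proposition \ref{prop:super}, the only possible solution is $x+B$. If $x\neq0$, it is a solution, with $L\equiv0$, because points are polar for $B$ (see \cite{DMX} for the case $Hd=1$). If $x=0$, it is not. Indeed, for small $\eps$,
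\[
L_T(B,\eps)\ge L_{\eps^{1/(2H)}}(B,\eps)\overset{law}{=}\eps^{(1/H-d)/2}L_1(B,1)\ge L_1(B,1)>0,
\]
so $L_T(B,\eps)$ does not tend to zero in probability. With \cite{HS} for $(d,H)=(1,\frac12)$, the solvability of \eqref{SDE} is thus decided for all $d$, $H$, $\alpha$ and $x$.
\end{rem}

\appendix
\section{Technical results}

The first lemma is a standard form of Khasminskii's lemma.

\begin{lem}\label{lem:kh}
Let $V$ be a continuous, adapted, nondecreasing process with $V_0=0$. Suppose that $E_s[V_t-V_s]\le M(t-s)^\delta$ for $0\le s\le t\le T$, where $\delta>0$. Then $E_s(V_t-V_s)^n\le n!\,M^n(t-s)^{n\delta}$, and $Ee^{\mu V_T}$ is bounded by a constant depending only on $\mu,M,\delta,T$.
\end{lem}
\begin{proof}
Write $(V_t-V_s)^n$ as $n!$ times an iterated integral and apply \eqref{proj} repeatedly. Summing the exponential series gives $E_se^{\mu(V_t-V_s)}\le2$ whenever $\mu M(t-s)^\delta\le\frac12$. Now split $[0,T]$ into finitely many such intervals.
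\end{proof}

\begin{lem}\label{lem:dyadic}
Let $p\ge1$, let $R$ be continuous on $[s,t]$, and put $t^n_k:=s+k2^{-n}(t-s)$. Then
\[
\|R\|_{p\text{-var};[s,t]}\le C_p\sum_{n\ge0}\Big(\sum_{k<2^n}|R_{t^n_{k+1}}-R_{t^n_k}|^p\Big)^{1/p}.
\]
\end{lem}
\begin{proof}
Let $R^n$ be the linear interpolation of $R$ at the points $t^n_k$. Then $R^{n+1}-R^n$ is a sum of tent functions over disjoint intervals. Its $p$-variation is at most $C_p$ times the $\ell^p$ norm of their heights. Each height is bounded by the larger of the two corresponding increments of level $n+1$. Sum over $n$ and use the lower semicontinuity of the $p$-variation.
\end{proof}

\begin{lem}\label{lem:known}
\begin{itemize}
\item[(i)] If $Z$ is a continuous semimartingale with $\int1_{\{Z>0\}}Z^{-1}d\langle Z\rangle<\infty$ a.s., then its right local time at $0$ vanishes.
\item[(ii)] Let $Y$ be a centered continuous Gaussian process. Let $G$ be measurable with $|G(y+y')-G(y)|\le M\|y'\|$ for all $y$ and all $y'$ in the Cameron--Martin space of $Y$, where $\|\cdot\|$ is the Cameron--Martin norm. Then $\|G(Y)-EG(Y)\|_{L^q}\le C_qM$ for all $q\in[1,\infty)$.
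\item[(iii)] Let $F(B)\in\D^{1,1}$ and let $h$ be in the Cameron--Martin space of $B$. Almost surely there is a locally absolutely continuous function $f$ with $f(0)=F(B)$ and $f(\lambda)=F(B+\lambda h)$ for almost every $\lambda\in\R$.
\end{itemize}
\end{lem}
\begin{proof}
Part (i) is due to Le Gall \cite{LG}; see \cite[Chapter IX, Lemma 3.3]{RY}. Part (ii) is Gaussian concentration; see \cite[Section 4.5]{Bo}. For (iii), approximate $F$ in $\D^{1,1}$ by smooth cylindrical functionals, and split $B$ into its Gaussian coordinate along $h$ and an independent remainder. By Fubini's theorem, a subsequence converges to $F$ almost surely and, on almost every line parallel to $h$, converges in $W^{1,1}_{\mathrm{loc}}$ and hence locally uniformly.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ART} L. Anzeletti, A. Richard, E. Tanr\'e, \emph{Regularisation by fractional noise for one-dimensional differential equations with distributional drift}, Electron. J. Probab. 28 (2023).

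\bibitem{BOPP} D. Ba\~nos, S. Ortiz-Latorre, A. Pilipenko, F. Proske, \emph{Strong solutions of SDE's with generalized drift and multidimensional fractional Brownian initial noise}, arXiv:1705.01616.

\bibitem{Bo} V. I. Bogachev, \emph{Gaussian Measures}, American Mathematical Society, 1998.

\bibitem{BLMa} O. Butkovsky, K. L\^e, T. Matsuda, \emph{Strong well-posedness and path-by-path uniqueness for fractional SDEs with integrable drifts}, arXiv:2611.16344.

\bibitem{BLMy} O. Butkovsky, K. L\^e, L. Mytnik, \emph{Stochastic equations with singular drift driven by fractional Brownian motion}, arXiv:2302.11937.

\bibitem{BM} O. Butkovsky, L. Mytnik, \emph{Weak uniqueness for singular stochastic equations}, arXiv:2405.13780.

\bibitem{CG} R. Catellier, M. Gubinelli, \emph{Averaging along irregular curves and regularisation of ODEs}, Stochastic Process. Appl. 126 (2016), 2323--2366.

\bibitem{DMX} R. C. Dalang, C. Mueller, Y. Xiao, \emph{Polarity of points for Gaussian random fields}, Ann. Probab. 45 (2017), 4700--4751.

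\bibitem{GG} L. Galeati, M. Gerencs\'er, \emph{Solution theory of fractional SDEs in complete subcritical regimes}, arXiv:2207.03475.

\bibitem{HS} J. M. Harrison, L. A. Shepp, \emph{On skew Brownian motion}, Ann. Probab. 9 (1981), 309--313.

\bibitem{JNO} P. Jorgensen, K.-H. Neeb, G. \'Olafsson, \emph{Reflection negative kernels and fractional Brownian motion}, arXiv:1805.02593.

\bibitem{Le} K. L\^e, \emph{A stochastic sewing lemma and applications}, Electron. J. Probab. 25 (2020).

\bibitem{LG} J.-F. Le Gall, \emph{Applications du temps local aux \'equations diff\'erentielles stochastiques unidimensionnelles}, S\'eminaire de Probabilit\'es XVII, Lecture Notes in Math. 986, Springer, 1983, 15--31.

\bibitem{LN} P. Lei, D. Nualart, \emph{A decomposition of the bifractional Brownian motion and some applications}, Statist. Probab. Lett. 79 (2009), 619--624.

\bibitem{Nu} D. Nualart, \emph{The Malliavin Calculus and Related Topics}, 2nd ed., Springer, 2006.

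\bibitem{NO} D. Nualart, Y. Ouknine, \emph{Regularization of differential equations by fractional noise}, Stochastic Process. Appl. 102 (2002), 103--116.

\bibitem{RY} D. Revuz, M. Yor, \emph{Continuous Martingales and Brownian Motion}, 3rd ed., Springer, 1999.

\bibitem{VZ} F. Viens, J. Zhang, \emph{A martingale approach for fractional Brownian motions and related path dependent PDEs}, Ann. Appl. Probab. 29 (2019), 3489--3540.

\bibitem{Zv} A. K. Zvonkin, \emph{A transformation of the phase space of a diffusion process that removes the drift}, Math. USSR-Sb. 22 (1974), 129--149.

\end{thebibliography}

\end{document}
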